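# The scrambling time of a compact Riemannian manifold

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

The out-of-time-order correlator of two quantum observables measures how far they are from commuting once one of them has evolved for a time $t$. Larkin and Ovchinnikov [LO] observed that the commutator is at first $h$ times a derivative of the classical flow. For a chaotic flow it should therefore reach order one at the *scrambling time* $\lambda^{-1}\log(1/h)$, where $\lambda$ is a rate of instability (see [BZ], [MSS]).

We prove this prediction for the Laplacian of an arbitrary compact Riemannian manifold, and we identify the rate. The choice of the rate is part of the problem. The initial growth rate of the squared commutator is in general not given by the Lyapunov exponent [RGG]. It can even be positive for an integrable system, which led Xu, Scaffidi and Cao [XSC] to ask whether scrambling is the same thing as chaos.

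The Egorov theorems of [BGP] and [BR] show that the commutator is small up to a time governed by the maximal expansion rate of the flow. On Anosov surfaces, Rivière [Ri] and Dyatlov, Jin and Nonnenmacher [DJN] replace this rate by that of each trajectory. For mean-field bosons, Lemm and Rademacher [LR] describe the commutator while it is still small. The later regime is explicit for linear maps of the torus, and has been studied numerically or formally for other systems ([GSJRW], [RUR]). We know of no earlier proof that the commutator becomes of order one for a general flow with a positive exponent. The difficulty is that, at a given time, the trajectories on which $h\|Dg^t\|$ is of order one may have small measure, while the expansion in powers of $h$ says nothing where this quantity is large.

Let $M$ be a smooth compact connected Riemannian manifold without boundary, of dimension $n\ge2$, and let $\Delta\geq0$ be its Laplacian. Let $(\Psi_j)$ be an orthonormal basis with $\sqrt\Delta\,\Psi_j=\omega_j\Psi_j$, and let $N(R)$ be the number of $\omega_j\le R$. For a bounded operator $A$ we set
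$$A(t)=e^{it\sqrt\Delta}Ae^{-it\sqrt\Delta},\qquad \langle A\rangle_R=\frac1{N(R)}\sum_{\omega_j\le R}\langle A\Psi_j,\Psi_j\rangle,\qquad \|A\|_R^2=\langle A^*A\rangle_R .\tag{1.1}$$
The semiclassical parameter is $h=1/R$.

On the classical side, let $g^t$ be the Hamiltonian flow of $|\xi|$ on $T^*M\setminus0$. It commutes with dilations in $\xi$ and restricts to the geodesic flow on $S^*M$. Let $\mu$ be the Liouville probability measure on $S^*M$, and put
$$\lambda(z)=\lim_{t\to+\infty}\frac1t\log\|Dg^t(z)\|,\qquad \lambda_*=\mathop{\rm ess\,sup}_{\mu}\lambda .\tag{1.2}$$
The limit exists almost everywhere. We assume nothing about curvature, ergodicity or uniform hyperbolicity.

The first result says that nothing happens before the time $\lambda_*^{-1}\log R$.

**Theorem 1.1.** *Let $A$ and $B$ be classical pseudodifferential operators of order $0$ on $M$, and let $\tau>0$ satisfy $\tau\lambda_*<1$. Then*
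$$\lim_{R\to\infty}\ \sup_{|t|\le\tau\log R}\big\|[A(t),B]\big\|_R=0 .\tag{1.3}$$

To describe what happens next we use multiplication by random phases. Fix a smooth immersion $F=(f_1,\dots,f_m):M\to\mathbb R^m$ and $\delta>0$. Let $\eta,\eta'$ be independent centered Gaussian vectors in $\mathbb R^m$ with covariance $\delta^{-2}I$. Put $V=e^{i\eta\cdot F}$ and $W=e^{i\eta'\cdot F}$. These observables resolve positions at the scale $\delta$, which does not depend on $R$. Their correlator is
$$\mathcal O_\delta(R,t)=\mathbb E\,{\rm Re}\,\big\langle V(t)^*W^*V(t)W\big\rangle_R=1-\tfrac12\,\mathbb E\,\big\|[V(t),W]\big\|_R^2 .\tag{1.4}$$
The main result is that it converges to the distribution function of the Lyapunov exponent.

**Theorem 1.2.** *Let $\tau>0$ satisfy $\tau\lambda_*<9/8$. There is a function $\epsilon(\delta)$, tending to $0$ with $\delta$, such that, whenever $t(R)/\log R\to\tau$,*
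$$\mu\{\tau\lambda<1\}\le\liminf_{R\to\infty}\mathcal O_\delta(R,t(R))\le\limsup_{R\to\infty}\mathcal O_\delta(R,t(R))\le\mu\{\tau\lambda\le1\}+\epsilon(\delta).\tag{1.5}$$

If the flow is ergodic and $\lambda_*>0$, for instance in negative curvature in any dimension, the correlator thus drops from $1$ to at most $\epsilon(\delta)$ as $\tau$ crosses $1/\lambda_*$. The threshold is also visible on fixed observables.

**Corollary 1.3.** *a) If $1<\tau\lambda_*<9/8$ and $t(R)/\log R\to\tau$, then*
$$\liminf_{R\to\infty}\ \sum_{i,j=1}^m\big\|[f_i(t(R)),f_j]\big\|_R^2>0 .$$
*Hence the time in theorem 1.1 is optimal on every manifold.*

*b) The geodesic flow has positive entropy with respect to $\mu$ if and only if (1.3) fails for some $\tau>0$ and some operators $A,B$ of multiplication by smooth functions.*

Part b) adds positive entropy to the properties of the flow that have a quantum characterization, like ergodicity and weak mixing (Sunada [Su], Zelditch [Ze]). It also answers the question of [XSC] in this setting: a commutator of order one in logarithmic time is equivalent to chaos on a set of positive measure.

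Some upper bound on $t$ is needed in theorem 1.2, since the correlator is almost periodic in $t$. The value $9/8$ comes from the proof and we do not claim that it is optimal. Nor do we determine the contribution of the set $\{\tau\lambda=1\}$.

The proof writes the commutator as a Moyal bracket and does not expand it. Each local frequency of one symbol displaces the other symbol by a vector proportional to Planck's constant. Since the flow is homogeneous, we can vary this constant while keeping both symbols fixed. The displacement then runs along a segment, and where $\tau\lambda>1$ the flow stretches this segment to macroscopic length.

Section 2 states the facts on Weyl calculus that we need, and section 3 those on Lyapunov exponents. They are proved in appendices A and B. Theorem 1.1 is proved in section 4, and theorem 1.2 and its corollary in section 5.

## 2. Weyl calculus and Hilbert-Schmidt operators.

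Throughout, $h=1/R$, $L=\log R$, and limits are taken as $R\to\infty$. We quantize with the parameter $\hbar=uh$, where $u\in[1,2]$ is fixed. We set
$$\|C\|_\hbar=(2\pi\hbar)^{n/2}\|C\|_{HS},$$
and write $C\simeq C'$ if $\|C-C'\|_\hbar\to0$. For the standard semiclassical calculus we refer to [Zw].

A *shell* is a set $\{c_1\le|\xi|\le c_2\}$ with $c_1>0$. A family of functions $c$ is in $S_\rho$ if $\nabla^kc=O(h^{-\rho k})$ on each shell, for each $k$. It is in $S^c_\rho$ if moreover it is supported in a fixed shell.

Let $Op^w$ be the Weyl quantization on $\mathbb R^n$ with parameter $\hbar$, and $\#$ the corresponding product of symbols. Then $\|Op^w(c)\|_\hbar=\|c\|_{L^2}$. We identify functions on $M$ with half-densities. If $c$ is supported over a fixed compact subset of a chart $U$, we set $Op_U(c)=\zeta\, Op^w(c)\,\zeta$, where $\zeta\in C_c^\infty(U)$ equals $1$ near that subset. With a partition of unity $(\zeta_j)$ subordinate to charts $U_j$, we set $Op(c)=\sum Op_{U_j}(\zeta_jc)$. Thus
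$$\|Op(c)\|_\hbar\le C\|c\|_{L^2}.\tag{2.1}$$
If $c\in S^c_\rho$ and $\rho<1/2$, these operators are also uniformly bounded on $L^2$. In the Hilbert-Schmidt norm, part of the calculus survives for larger $\rho$.

**Proposition 2.1.** *Let $\rho<2/3$. There is $\epsilon_0>0$ such that, for $c\in S^c_\rho$, the following equalities hold up to $O(h^{\epsilon_0})$ in the norm $\|\cdot\|_\hbar$.*

*a) If $c$ is supported over a fixed compact subset of a chart $U$, then $Op(c)=Op_U(c)=Op^w(c)$.*

*b) If $P$ is a compactly microlocalized $\hbar$-pseudodifferential operator with principal symbol $p$, then*
$$P\,Op(c)=Op(pc)=Op(c)\,P,\qquad \tfrac i\hbar[P,Op(c)]=Op(\{p,c\}).$$

We now give a formula for the norm of a Moyal bracket which needs no regularity of one of the two symbols. Let $\varphi\ge0$ be smooth on $\mathbb R^{2n}$, supported in the unit ball, with $\|\varphi\|_{L^2}=1$. Put $\varphi_h(y)=h^{-n/2}\varphi(y/\sqrt h)$ and
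$$\mathcal T\beta(z,q)=(2\pi)^{-n}\int_{\mathbb R^{2n}}\beta(z+y)\varphi_h(y)e^{-iq\cdot y}dy .$$
By Plancherel's formula, for every $z$ and every vector $e$,
$$\int|\mathcal T\beta(z,q)|^2dq=\int|\beta(z+y)|^2\varphi_h(y)^2dy,\tag{2.2}$$
$$\int|q\cdot e|^2|\mathcal T\beta(z,q)|^2dq\le C\sup_{|y|\le\sqrt h}\Big(|e\cdot\nabla\beta|^2+h^{-1}|e|^2|\beta|^2\Big)(z+y).\tag{2.3}$$
Let $J(q_x,q_\xi)=(q_\xi,-q_x)$. To the frequency $q$ we associate the displacement $v=v(q)=\frac h2Jq$.

**Proposition 2.2.** *Let $\rho<1/2$, let $\alpha$ satisfy $\nabla^k\alpha=O(h^{-\rho k})$ uniformly on $\mathbb R^{2n}$ for all $k\geq0$, and let $\beta$ be bounded in $L^2(\mathbb R^{2n})$. Then $\|\alpha\#\beta-\beta\#\alpha\|_{L^2}^2=I_u(\alpha,\beta)+o(1)$, where*
$$I_u(\alpha,\beta)=\iint\big|\alpha(z+uv)-\alpha(z-uv)\big|^2\,|\mathcal T\beta(z,q)|^2\,dz\,dq .\tag{2.4}$$

Note that neither $\mathcal T$ nor $v$ depends on $u$.

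## 3. Lyapunov exponents and stretched segments.

We measure tangent vectors with a dilation invariant Riemannian metric on $T^*M\setminus0$, and we regard subsets of $S^*M$ as conic sets. Since $Dg^t$ is symplectic, its norm is comparable to that of its inverse, and $\lambda$ is also the top exponent for negative times.

The first proposition removes the trajectories whose derivative grows too fast.

**Proposition 3.1.** *Let $\sigma>0$, $\ell\ge0$, $\rho>\ell\sigma$, and let $s=s(R)$ satisfy $|s|\le\sigma L$. There are a fixed integer $K$ and a family of smooth functions $\chi$, homogeneous of degree $0$ and with values in $[0,1]$, with the following properties. Put $T=s/K$ and $\chi_k=\prod_{0\le i<k}\chi\circ g^{iT}$.*

*a) One has $\mu\{\lambda\le\ell,\ \chi\ne1\}\to0$, and the same holds for $\chi_K$.*

*b) For each fixed smooth $c$, the functions $(\chi_k\cdot c\circ g^{kT})\circ g^{r}$ are bounded in $S_\rho$ for $0\le k\le K$ and $|r|\le|T|$.*

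We call $\chi_K$ a *cutoff of type* $(s,\ell,\rho)$.

We next recall the consequences of the Oseledets theorem that we use (see [BP]). For almost every $z$ with $\lambda(z)>0$, let $E^\pm(z)$ be the Oseledets spaces of exponents $\pm\lambda(z)$. Let $\Pi_z^\pm$ be the projections on them along the other Oseledets spaces. Two Oseledets spaces are symplectically orthogonal unless their exponents are opposite. Hence the $E^\pm$ are isotropic and, on a compact subset of a canonical chart,
$$|\Pi^+_zJq|\ge c\,|q\cdot e|\qquad\text{for all unit vectors }e\in E^-(z).\tag{3.1}$$

Let $\pi:T^*M\to M$ be the projection. The image of a Lagrangian subspace under the linearized geodesic flow meets $\ker d\pi$ only at a discrete set of times ([Pa], proposition 2.11). The spaces $E^\pm$ are tangent to the level sets of $|\xi|$ and lie in Lagrangian subspaces. By invariance and Fubini's theorem, $d(F\circ\pi)$ is therefore injective on $E^\pm(z)$ for almost every such $z$.

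For $\gamma>0$, let $Z_\gamma$ be the invariant set where $\lambda\ge4\gamma$ and all exponents other than $\pm\lambda$ have modulus at most $\lambda-2\gamma$. For $0<\varepsilon\le\gamma/4$ there is a measurable function $C(z)$, finite almost everywhere on $Z_\gamma$, with $C(g^rz)\le e^{\varepsilon|r|}C(z)$, such that for $r\ge0$
$$\begin{gathered}\|Dg^{\pm r}(z)\|\le C(z)e^{(\lambda+\varepsilon)r},\qquad \|Dg^{\mp r}(z)|_{E^\pm}\|\le C(z)e^{-(\lambda-\varepsilon)r},\\ \|Dg^{\pm r}(z)(1-\Pi_z^\pm)\|\le C(z)e^{(\lambda-\gamma)r}.\end{gathered}\tag{3.2}$$
Let $\mathcal P\subset Z_\gamma$ be the set where $C(z)\le C_0$ and $|d(F\circ\pi)e|\ge|e|/C_0$ for all $e\in E^\pm(z)$. Then $\mu(Z_\gamma\setminus\mathcal P)\to0$ as $C_0\to\infty$.

For $s>0$, we say that a point $z$ and a vector $v$ form a pair *stretched for the time $\pm s$* if
$$z\in\mathcal P,\quad g^{\pm s}z\in\mathcal P,\quad |\Pi_z^\pm v|\ge e^{-(\lambda(z)-2\varepsilon)s},\quad |v|\le e^{\gamma s/2}|\Pi^\pm_zv| .\tag{3.3}$$
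Finally, put $k_\delta(y)=\mathbb E\,e^{i\eta\cdot y}=e^{-|y|^2/2\delta^2}$.

**Proposition 3.2.** *Let $X$ be a compact subset of $T^*U\setminus0$, where $U$ is a chart. There are $C_1$ and $s_0$, depending on $X,F,\gamma,\varepsilon,C_0$, with the following property. Let $s\ge s_0$, $z,v\in\mathbb R^{2n}$, $y_0\in\mathbb R^m$, and let $I$ be an interval of length at most $2$. Let $I'$ be the set of $r\in I$ such that $z+rv\in X$ and $(z+rv,v)$ is stretched for the time $\pm s$. Then, for all $\delta>0$,*
$$\int_{I'}k_\delta\big(F\circ\pi\circ g^{\pm s}(z+rv)-y_0\big)\,dr\le C_1\delta .\tag{3.4}$$

## 4. Egorov's theorem in Hilbert-Schmidt norm and proof of theorem 1.1.

In this section $A$ and $B$ are classical pseudodifferential operators of order $0$ and of norm at most $1$. Their principal symbols $a,b$ are homogeneous of degree $0$ and bounded by $1$.

**Theorem 4.1.** *Let $\psi\in C_c^\infty(0,\infty)$ and $|s|\le\sigma L$, with $\sigma\lambda_*<2/3$. Then*
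$$A(s)\,\psi(\hbar\sqrt\Delta)\simeq Op\big(\psi(|\xi|)\,a\circ g^s\big).$$

The constant $2/3$ is that of [BR], where the maximal expansion rate appears in place of $\lambda_*$. As Amour, Khodja and Nourrigat [AKN] do for the trace norm and bounded times, we estimate the Moyal remainder in an integral norm of the symbol and transport it by Duhamel's formula. Here this also lets us discard sets of small measure.

*Proof.* Take $\psi_1,\psi_2\in C_c^\infty(0,\infty)$ with $\psi_1=1$ near ${\rm supp}\,\psi$ and $\psi_2=1$ on ${\rm supp}\,\psi_1$. Put
$$P=\hbar\sqrt\Delta\,\psi_2(\hbar\sqrt\Delta),\qquad C=\psi_1(\hbar\sqrt\Delta)\,A\,\psi(\hbar\sqrt\Delta),\qquad c=\psi(|\xi|)\,a .$$
Then $A\psi(\hbar\sqrt\Delta)\simeq C\simeq Op(c)$ and $C(s)=e^{isP/\hbar}Ce^{-isP/\hbar}$.

Apply proposition 3.1 with $\ell=\lambda_*$ and $\sigma\lambda_*<\rho<2/3$. Set $c_k=\chi_k\cdot c\circ g^{kT}$, so that $c_{k+1}=\chi\cdot c_k\circ g^T$. The norm $\|\cdot\|_\hbar$ is unitarily invariant, so Duhamel's formula and proposition 2.1 b) give
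$$\big\|e^{iTP/\hbar}Op(c_k)e^{-iTP/\hbar}-Op(c_k\circ g^T)\big\|_\hbar\le C'Lh^{\epsilon_0}.$$
By (2.1) and proposition 3.1 a), we have $Op(c_k\circ g^T)\simeq Op(c_{k+1})$ and $Op(c_K)\simeq Op(c\circ g^s)$. The theorem follows in $K$ steps. $\square$

Let $U$ be a chart, let $\theta\in C_c^\infty(T^*U\setminus0)$ be real, and put $\Theta=Op_U(\theta)$. Fix $\theta_1\in C_c^\infty(T^*U\setminus0)$ with values in $[0,1]$, equal to $1$ near ${\rm supp}\,\theta$.

**Proposition 4.2.** *Let $|s|,|s'|\le\sigma L$ with $\sigma\lambda_*<2/3$. Let $\alpha\in S_\rho$, $\rho<1/2$, be supported in ${\rm supp}\,\theta_1$, with $|\alpha|\le1$, and let $\beta$ be bounded in $L^2(\mathbb R^{2n})$. Then*
$$\Big|\,\big\|[A(s),B(-s')]\Theta\big\|_\hbar-I_u(\alpha,\beta)^{1/2}\Big|\le2\|\theta(\alpha-a\circ g^s)\|_{L^2}+2\|\beta-\theta\, b\circ g^{-s'}\|_{L^2}+o(1).$$

*Proof.* Take $\psi$ with $\psi(|\xi|)=1$ near ${\rm supp}\,\theta$. Then $\Theta\simeq\psi(\hbar\sqrt\Delta)\Theta\simeq\Theta\psi(\hbar\sqrt\Delta)$, and $[A(s),\psi(\hbar\sqrt\Delta)]$ has operator norm $O(h)$ uniformly in $s$. Theorem 4.1, with the symbol $c_K$ of its proof, and proposition 2.1 give
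$$A(s)\Theta\simeq\Theta A(s)\simeq Op^w(\theta\,a\circ g^s).$$
In the same way $B(-s')\Theta\simeq\Theta B(-s')\simeq Op^w(\tilde\beta)$, where $\tilde\beta=\theta\,b\circ g^{-s'}$.

The operator $\tilde A=Op_U(\alpha)$ is uniformly bounded, and $\tilde A\Theta\simeq\Theta\tilde A\simeq Op^w(\theta\alpha)$. Hence, up to errors of norm at most $\|\theta(\alpha-a\circ g^s)\|_{L^2}+o(1)$ in each line,
$$A(s)B(-s')\Theta\approx A(s)\Theta B(-s')\approx\tilde A\,\Theta B(-s')\approx Op^w(\alpha\#\tilde\beta),$$
$$B(-s')A(s)\Theta\approx B(-s')\tilde A\Theta\approx B(-s')\Theta\tilde A\approx Op^w(\tilde\beta\#\alpha).$$
Now apply proposition 2.2. Since $\mathcal T$ is an isometry, replacing $\tilde\beta$ by $\beta$ changes $I_u^{1/2}$ by at most $2\|\beta-\tilde\beta\|_{L^2}$. $\square$

**Lemma 4.3.** *Let $|s|\le\sigma L$ and $|s'|\le\sigma'L$, with $\sigma\lambda_*<1/2$ and $\sigma'\lambda_*<2/3$. If $0\le\ell\le\lambda_*$ and $\ell(\sigma+\sigma')<1$, then*
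$$\limsup\big\|[A(s),B(-s')]\Theta\big\|_\hbar\le4\,\|\theta\,1_{\{\lambda>\ell\}}\|_{L^2}.$$

*Proof.* Choose $\rho\in(\ell\sigma,1/2)$ and $\rho'>\ell\sigma'$ with $\rho+\rho'<1$. Let $\chi,\chi'$ be cutoffs of types $(s,\ell,\rho)$ and $(-s',\ell,\rho')$. Apply proposition 4.2 to $\alpha=\theta_1\chi\, a\circ g^s$ and $\beta=\theta\chi'\,b\circ g^{-s'}$. Each of the two norms on the right is at most $\|\theta1_{\{\lambda>\ell\}}\|_{L^2}+o(1)$. By (2.3),
$$I_u(\alpha,\beta)\le Ch^{2-2\rho}\iint|q|^2|\mathcal T\beta|^2\,dz\,dq\le Ch^{2-2\rho}(h^{-2\rho'}+h^{-1})\to0 .\qquad\square$$

It remains to return to eigenfunctions. Let $\psi\in C_c^\infty(0,\infty)$ be real, and write $\psi(|\xi|)^2=\sum\theta_{(k)}^2$ with finitely many real smooth $\theta_{(k)}$, each supported over a chart. Then $\psi(\hbar\sqrt\Delta)^2-\sum\Theta_{(k)}\Theta_{(k)}^*$ has trace norm $O(h^{1-n})$. If $t=s+s'$, the operators $[A(t),B]$ and $[A(s),B(-s')]$ are conjugate under the wave group. Therefore
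$$(2\pi\hbar)^n\sum_j\psi(\hbar\omega_j)^2\big\|[A(t),B]\Psi_j\big\|^2=\sum_k\big\|[A(s),B(-s')]\Theta_{(k)}\big\|_\hbar^2+o(1).\tag{4.1}$$
We also use Weyl's law, $(2\pi h)^nN(R)\to{\rm vol}\{|\xi|\le1\}$.

*Proof of theorem 1.1.* Let $|t(R)|\le\tau L$. Take $u=1$, $s=s'=t/2$, $\sigma=\sigma'=\tau/2$ and $\ell=\lambda_*$. By lemma 4.3, the expression (4.1) tends to $0$. Choose $\psi=1$ on $[r,1]$. The frequencies below $rR$ form a proportion $r^n+o(1)$ of those below $R$, and $r>0$ is arbitrary. $\square$

## 5. Proof of theorem 1.2.

If $\tau\lambda_*<1$, the result follows from theorem 1.1 and dominated convergence. Assume then $1\le\tau\lambda_*<9/8$. Choose $\sigma,\rho,\kappa$ with
$$\sigma\lambda_*<\rho<1/2,\qquad(\tau-2\sigma)\lambda_*<\kappa<1/8 ,$$
and put $s=\sigma L$, $s'=t-s$, $s_1=t-2s$. We have $\tau>2\sigma$, $\sigma\lambda_*>7/16$ and $(\tau-\sigma)\lambda_*<5/8$. For large $R$, therefore, $s\le s'\le2s$, and proposition 4.2 applies.

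Let $\chi^\pm$ be cutoffs of types $(\pm s,\lambda_*,\rho)$. With $\theta,\theta_1$ as in section 4, set
$$\Gamma=F\circ\pi\circ g^s,\qquad\alpha=\alpha_0\,e^{i\eta\cdot\Gamma},\qquad\alpha_0=\theta_1\chi^+,$$
$$\Gamma'=F\circ\pi\circ g^{-s'},\qquad\beta=\beta_0\,e^{i\eta'\cdot\Gamma'},\qquad\beta_0=\theta\cdot\chi^-\circ g^{-s_1}.$$
Proposition 3.1 b), applied to $1$ and to the $f_i$, gives $|\nabla\alpha|\le C(1+|\eta|)h^{-\rho}$. The same argument applies to the other functions of this form below.

Let $d\nu=\mathbb E\,|\mathcal T\beta(z,q)|^2dz\,dq$. By (2.2), the marginal of $\nu$ in $z$ has a bounded density, which tends to $\theta^2$ in $L^1$. Proposition 4.2, dominated convergence and the independence of $\eta$ and $\eta'$ give
$$\mathcal C_u(\theta):=\mathbb E\big\|[V(s),W(-s')]\Theta\big\|_\hbar^2=\int\mathbb E\,|\alpha(z+uv)-\alpha(z-uv)|^2\,d\nu+o(1),\tag{5.1}$$
where
$$\mathbb E|\alpha(z')-\alpha(z)|^2=\alpha_0(z')^2+\alpha_0(z)^2-2\alpha_0(z')\alpha_0(z)\,k_\delta\big(\Gamma(z')-\Gamma(z)\big).\tag{5.2}$$
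Here and below, the terms $o(1)$ may depend on $\delta$.

*The first inequality of (1.5).* The expression (5.2) is at most $2$, so $\limsup\mathcal C_1(\theta)\le2\int\theta^2$. Lemma 4.3, with $\ell$ increasing to $1/\tau$, also gives
$$\limsup\mathcal C_1(\theta)\le16\int_{\{\tau\lambda\ge1\}}\theta^2 .$$
In (4.1), replace each $\theta_{(k)}$ by the pair $\theta_{(k)}\sin\vartheta$, $\theta_{(k)}\cos\vartheta$, where $\vartheta$ is smooth and $\sin\vartheta$ approximates $1_{\{\tau\lambda\ge1\}}$ in $L^2$ on the support of $\psi(|\xi|)$. Use the first bound for the sine and the second for the cosine. For $u=1$, the expectation of (4.1) then has upper limit at most
$$2\mu\{\tau\lambda\ge1\}\int\psi(|\xi|)^2dx\,d\xi .$$
Letting $\psi$ approach $1_{[0,1]}$ and using Weyl's law, we get $\limsup\mathbb E\|[V(t),W]\|_R^2\le2\mu\{\tau\lambda\ge1\}$. This is the first inequality.

For the last inequality we shall average (5.1) over $u$. We must prevent the segments $z+uv$ from lying in the small set where (3.3) fails. This is the purpose of the next lemma: after a slight change of $v$, the measure $\nu$ is almost invariant along these segments.

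**Lemma 5.1.** *There is a measurable vector $w=w(z,q)$, with $|w|\le Ch^{1/2-\kappa}$, such that $\nu\{|v-w|>\sqrt h\,L\}\to0$ and*
$$\int\Phi(z+rw,w)\,d\nu=\int\Phi(z,w)\,d\nu+o(1),\tag{5.3}$$
*uniformly for $|r|\le4$ and for Borel functions $|\Phi|\le1$.*

*Proof.* In this proof the constants may depend on $\delta$. Tile $\mathbb R^{2n}$ by cubes $Q$ of side $h^{3/8}$, and keep those which meet the support of the marginal of $\nu$. Let $\chi^1$ be a cutoff of type $(-s_1,\lambda_*,\kappa)$. Call $Q$ good if it contains a point $z_Q$ with $\chi^1(z_Q)=1$. The other cubes have total volume $o(1)$.

Let $Q$ be good. Then $\chi^1\ge1/2$ on $3Q$. By proposition 3.1 b), the first and second derivatives of $g^{-s_1}$ are $O(h^{-\kappa})$ and $O(h^{-2\kappa})$ on $3Q$. The image of $3Q$ thus lies in one canonical chart of a fixed finite atlas. In that chart, $D=Dg^{-s_1}(z_Q)$ is a symplectic matrix with $\|D^{\pm1}\|\le Ch^{-\kappa}$. For $z\in3Q$ and any vector $e$,
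$$|Dg^{-s_1}(z)e|\le|De|+Ch^{3/8-2\kappa}|e|\le C|De| ,$$
since $3\kappa<3/8$. Now $\beta$ is the product of $\theta$ with $(\chi^-e^{i\eta'\cdot F\circ\pi\circ g^{-s}})\circ g^{-s_1}$, and $\kappa<\rho$. Hence
$$|e\cdot\nabla\beta|\le C(1+|\eta'|)\,h^{-\rho}\,|De|\quad\text{on }3Q.\tag{5.4}$$

Let $(e_i)$ be an orthonormal basis with $D^TDe_i=d_i^2e_i$, $d_i>0$. Let $q'$ be the orthogonal projection of $q$ on the span of those $e_i$ for which $d_i>h^{\rho-1/2}$, and put $v'=\frac h2Jq'$. Since $DJ=JD^{-T}$,
$$|Dv'|^2=\frac{h^2}4\sum_{d_i>h^{\rho-1/2}}\frac{(q\cdot e_i)^2}{d_i^2},\qquad|v-v'|^2=\frac{h^2}4\sum_{d_i\le h^{\rho-1/2}}(q\cdot e_i)^2 .$$
By (2.3) and (5.4), the $\nu$-integrals of these two quantities over $\{z\in Q\}$ are at most $Ch^{2-2\rho}|Q|$ and $Ch|Q|$. Let $\Omega_Q=\{q:|Dv'|\le\sqrt h\}$. Define $w=v'$ on $Q\times\Omega_Q$ for good $Q$, and $w=0$ elsewhere. Then $|w|\le Ch^{1/2-\kappa}$, and Chebyshev's inequality gives $\nu\{|v-w|>\sqrt hL\}\to0$.

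It is enough to prove (5.3) on each $Q\times\Omega_Q$, with an error $o(|Q|)$ uniform in $Q$. There $w$ depends only on $q$. Let $\partial_i$ be the derivative along the $i$-th column of $D^{-1}$. Then
$$\mathcal T\beta(z+rw,q)-\mathcal T\beta(z,q)=\sum_i(Dw)_i\int_0^r\mathcal T(\partial_i\beta)(z+r'w,q)\,dr' .$$
We integrate the square first in $z$, which removes the translation, and then in $q$. By (2.2) and (5.4),
$$\mathbb E\iint_{Q\times\Omega_Q}|\mathcal T\beta(z+rw,q)-\mathcal T\beta(z,q)|^2dz\,dq\le Ch^{1-2\rho}|Q| .$$
On the left of (5.3) we may therefore evaluate the density of $\nu$ at $z+rw$ instead of $z$. After a translation in $z$, it remains to replace $Q+rw$ by $Q$. The error is at most the $\nu$-measure of a layer of width $Ch^{1/2-\kappa}$ around $\partial Q$, which is $O(h^{1/8-\kappa}|Q|)$. $\square$

Since $h^{-\rho}\sqrt hL\to0$, we may replace $v$ by $w$ in (5.1). By (5.3), we may then replace the points $z\pm uw$ by $z+2uw$ and $z$. Outside a set of $\nu$-measure $o(1)$ we have $\alpha_0(z)=1$, and also $\alpha_0(z+2uw)=1$, by (5.3) again. Thus (5.2) yields
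$$\mathcal C_u(\theta)=2\int\theta^2-2\int k_\delta\big(\Gamma(z+2uw)-\Gamma(z)\big)\,d\nu+o(1).\tag{5.5}$$

We now determine the size and direction of $q$. Fix $\gamma>0$, put $\varepsilon=\gamma/(20(1+\tau))$, fix $C_0$, and let $Y=Z_\gamma\cap\{\tau\lambda\ge1+\gamma\}$. For large $R$ we have on $Y$
$$(\lambda-3\varepsilon)\,t\ge(1+\gamma/2)L,\qquad(\lambda-3\varepsilon)\,s'\ge(1/2+\gamma/4)L .\tag{5.6}$$
Choose a measurable field of unit vectors $e(z)\in E^-(z)$ on $Y$.

**Lemma 5.2.** *a) One has $\nu\{z\in Y,\ |q|>e^{(\lambda(z)+\varepsilon)s'}\}\to0$.*

*b) There are $C$, independent of $\gamma,C_0,\delta$, and $C_2$, independent of $\delta$, such that*
$$\limsup\ \nu\big\{z\in Y,\ |q\cdot e(z)|<e^{(\lambda(z)-3\varepsilon)s'}\big\}\le C_2\delta+C\mu(Z_\gamma\setminus\mathcal P).$$

*Proof.* a) It suffices to treat finitely many sets $\{\ell-\varepsilon/2\le\lambda\le\ell\}$ with $\tau\ell\ge1$. Choose $\rho'$ with
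$$\ell(\tau-\sigma)<\rho'<(\ell+\varepsilon/2)(\tau-\sigma).$$
Then $\rho'>1/2$. Let $\beta'=\theta\chi'e^{i\eta'\cdot\Gamma'}$, where $\chi'$ is a cutoff of type $(-s',\ell,\rho')$. The function $|\beta-\beta'|$ is bounded and tends to $0$ in measure on $\{\lambda\le\ell\}$. Since $\varphi_h^2$ is an approximate identity, (2.2) shows that $\mathcal T(\beta-\beta')\to0$ in $L^2(\{\lambda\le\ell\}\times\mathbb R^{2n})$. By (2.3), $\mathbb E\iint|q|^2|\mathcal T\beta'|^2=O(h^{-2\rho'})$. Chebyshev's inequality gives a).

b) Fix $z\in Y$, and write $e=e(z)$ and $d=e^{-(\lambda(z)-3\varepsilon)s'}$. By (5.6), $d\le\sqrt h$. We use the inequality
$$1_{\{|x|\le1\}}\le2\int_{-1}^1(1-|r|)e^{irx}dr$$
with $x=d\,q\cdot e$, then Plancherel's formula, and then take the expectation. This gives
$$\mathbb E\int_{|q\cdot e|\le1/d}|\mathcal T\beta(z,q)|^2dq\le Ch^{-n}\int_{|y|\le\sqrt h}\int_{-1}^1k_\delta\big(\Gamma'(z+y+rde)-\Gamma'(z+y)\big)\,dr\,dy .$$
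By proposition 3.2, the right side is at most
$$CC_1\delta+Ch^{-n}\,\big|\{y:\ |y|\le C\sqrt h,\ (z+y,de)\text{ is not stretched for the time }-s'\}\big| .$$

We integrate over the points $z\in Y$ near ${\rm supp}\,\theta$. Translations are continuous in measure on measurable functions. So, outside a set of $z$ whose volume is $o(1)$ uniformly in $y$, we have $z+y\in Z_\gamma$, $\lambda(z+y)\ge\lambda(z)-\varepsilon/2$ and $|\Pi^-_{z+y}e(z)|\ge1/2$. For these $z$ and for large $R$, the last two conditions of (3.3) hold. The flow preserves volume, so the first two fail on a set of volume at most $C\mu(Z_\gamma\setminus\mathcal P)$. $\square$

*End of the proof of theorem 1.2.* Suppose that $z\in Y$, that $z$ and $g^sz$ are in $\mathcal P$, that $|v-w|\le\sqrt hL$, and that $(z,q)$ is in neither set of lemma 5.2. By (3.1) and (5.6),
$$|\Pi_z^+v|\ge c\,h\,e^{(\lambda-3\varepsilon)s'}\ge c\,h^{1/2-\gamma/4}.$$
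The projections $\Pi^+_z$ are uniformly bounded on $\mathcal P$. So, for large $R$,
$$|\Pi_z^+w|\ge\tfrac c2\,h\,e^{(\lambda-3\varepsilon)s'},\qquad|w|\le Ch\,e^{(\lambda+\varepsilon)s'} .$$
The first bound and (5.6) give the third condition of (3.3). The fourth holds because $4\varepsilon s'\le8\varepsilon s\le2\gamma s/5$. Hence $(z,w)$ is stretched for the time $s$. We have shown that
$$\limsup\ \nu\{(z,w)\text{ is not stretched for the time }s\}\le\int_{Y^c}\theta^2+C_2\delta+C\mu(Z_\gamma\setminus\mathcal P).\tag{5.7}$$

Let $0<\iota\le1$, and average (5.5) over $u\in[1,1+\iota]$. For the $u$ such that $(z+2uw,w)$ is stretched, apply proposition 3.2 with $y_0=\Gamma(z)$. For the others use $k_\delta\le1$, then (5.3) and (5.7). We obtain
$$\liminf\ \frac1\iota\int_1^{1+\iota}\mathcal C_u(\theta)\,du\ \ge\ 2\int_Y\theta^2-C_3\frac\delta\iota-C\mu(Z_\gamma\setminus\mathcal P),\tag{5.8}$$
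with $C_3$ independent of $\delta$, and $C$ independent of $C_0$ and $\delta$.

Take $\psi\in C_c^\infty(0,1)$ with $0\le\psi\le1$. Then $\psi(\hbar\omega_j)^2\le1_{\{\omega_j\le R\}}$ for all $u\ge1$. By (4.1), (5.8) and Weyl's law,
$$\liminf\ \mathbb E\big\|[V(t),W]\big\|_R^2\ \ge\ \frac{2\mu(Y)\int\psi(|\xi|)^2dx\,d\xi}{(1+\iota)^n\,{\rm vol}\{|\xi|\le1\}}-C_4\frac\delta\iota-C_\psi\,\mu(Z_\gamma\setminus\mathcal P).$$
As $\gamma\to0$, $\mu(Y)$ tends to $\mu\{\tau\lambda>1\}$. We choose $\gamma$ and $\iota$ small and $\psi$ close to $1_{[0,1]}$, then $C_0$ large, and finally $\delta$ small. The right side is then as close as we wish to $2\mu\{\tau\lambda>1\}$. By (1.4), this is the last inequality of (1.5). $\square$

*Proof of corollary 1.3.* a) Let $\mathsf P_R$ be the projector on the $\Psi_j$ with $\omega_j\le R$. For a smooth function $f$ we have $\|[f,\mathsf P_R]\|_{HS}=o(R^{n/2})$, as one sees by approximating $\mathsf P_R$ by $\psi(h\sqrt\Delta)$. The same holds for $f(t)$, uniformly in $t$. Consequently, if $|f|=1$, multiplying a uniformly bounded family of operators on the right by $f$ or by $f(t)$ changes $\|\cdot\|_R$ by $o(1)$.

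Now use twice the identity $[e^{iX},X']=i\int_0^1e^{irX}[X,X']e^{i(1-r)X}dr$. If $S$ denotes the sum in a), we find for fixed $\eta,\eta'$ that $\|[V(t),W]\|_R\le|\eta||\eta'|S^{1/2}+o(1)$. The left side is at most $2$, so dominated convergence gives
$$\mathbb E\|[V(t),W]\|_R^2\le2m^2\delta^{-4}S+o(1).$$
Since $\mu\{\tau\lambda>1\}>0$, theorem 1.2 bounds the left side from below if $\delta$ is fixed small enough.

b) By Pesin's formula ([Pe], [BP]), the entropy is the integral of the sum of the positive exponents. It is therefore positive if and only if $\lambda_*>0$. It remains to apply theorem 1.1 and part a). $\square$

## Appendix A. Proof of propositions 2.1 and 2.2.

Both proofs use the formulas (see [F], [Zw])
$$e^{ik\cdot z}\#c=e^{ik\cdot z}\,c(z+\tfrac\hbar2Jk),\qquad c\,\#\,e^{ik\cdot z}=e^{ik\cdot z}\,c(z-\tfrac\hbar2Jk).\tag{A.1}$$

*Proof of proposition 2.1.* a) The kernel of $Op^w(c)$ at $(x+\hbar y/2,\,x-\hbar y/2)$ is $\hbar^{-n}\check c(x,y)$, where
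$$\check c(x,y)=(2\pi)^{-n}\int c(x,\xi)e^{iy\cdot\xi}d\xi .$$
The norm $\|\cdot\|_\hbar$ of an operator whose kernel is written in this way is a constant times the $L^2(dx\,dy)$ norm of the corresponding function.

Fix $\rho_1\in(\rho,2/3)$. Integration by parts in $\xi$ shows that the region $|y|\ge h^{-\rho_1}$ contributes $O(h^\infty)$. Since $\hbar h^{-\rho_1}\to0$, the cutoffs $\zeta$ can be removed. It remains to study a change of coordinates $G$.

The transported kernel corresponds to the function
$$\check c\Big(G(x)+O(h^2|y|^2),\ G'(x)y+O(h^2|y|^3)\Big)\,|\det G'(x)|\,\big(1+O(h|y|)\big).$$
The transported symbol corresponds to $\check c(G(x),G'(x)y)\,|\det G'(x)|$. Join the two arguments of $\check c$ by a segment. When $y$ is rescaled by $h^{\rho_1}$ in both source and target, the intermediate maps are $C^1$-close, on bounded sets, to the fixed diffeomorphism $(x,y)\mapsto(G(x),G'(x)y)$. They therefore have bounded multiplicity and Jacobians bounded below. By the mean value formula, the $L^2$ norm of the difference is at most
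$$C\big(h^{2-2\rho_1}\|\nabla_x\check c\|_{L^2}+h^{2-3\rho_1}\|\nabla_y\check c\|_{L^2}+h^{1-\rho_1}\|\check c\|_{L^2}\big)+O(h^\infty).$$
We have $\|\nabla_x\check c\|_{L^2}=O(h^{-\rho})$, and $\|\nabla_y\check c\|_{L^2}=O(1)$ because $\xi$ is bounded on the support of $c$. The difference is thus bounded by a positive power of $h$. Applying this to each $\zeta_jc$ proves a).

b) By a) and linearity we may work in one chart. Modulo $O(h^\infty)$, we may there replace $P$ by $Op^w(p_0+\hbar p_1)$, where $p_0=p$ near ${\rm supp}\,c$, and $p_0,p_1$ are bounded in $\mathcal S(\mathbb R^{2n})$. Write $p_i$ as a Fourier integral and use Taylor's formula in (A.1). The terms of even order cancel in the commutator, so
$$\|p_i\#c-p_ic\|_{L^2}+\|c\#p_i-p_ic\|_{L^2}\le Ch\|\nabla c\|_{L^2},$$
$$\big\|\tfrac i\hbar(p_0\#c-c\#p_0)-\{p_0,c\}\big\|_{L^2}\le Ch^2\|\nabla^3c\|_{L^2}.$$
All the errors are therefore $O(h^{1-\rho}+h^{2-3\rho})$. $\square$

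*Proof of proposition 2.2.* By (A.1), the map $\beta\mapsto\alpha\#\beta-\beta\#\alpha$ is the Weyl operator $\mathsf m^w$ on $L^2(\mathbb R^{2n})$, with Planck constant $1$, whose symbol is
$$\mathsf m(z,q)=\alpha(z-uv(q))-\alpha(z+uv(q)).$$
Make the unitary rescaling $z=\sqrt h\,\tilde z$, $q=\tilde q/\sqrt h$. The window becomes $\varphi$, and every derivative of $\mathsf m$ of positive order becomes $O(h^{1/2-\rho})$. By the composition formula and the Calderón-Vaillancourt theorem, $(\mathsf m^w)^*\mathsf m^w=(|\mathsf m|^2)^w+o(1)$ in operator norm.

The Weyl symbol of $\mathcal T^*|\mathsf m|^2\mathcal T$ is the convolution of $|\mathsf m|^2$ with the Wigner function of the window [F], a fixed Schwartz function of integral $1$. It differs from $|\mathsf m|^2$ by $O(h^{1/2-\rho})$, together with all derivatives. Hence $(\mathsf m^w)^*\mathsf m^w=\mathcal T^*|\mathsf m|^2\mathcal T+o(1)$ in operator norm, which is the claim. $\square$

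## Appendix B. Proof of propositions 3.1 and 3.2.

*Proof of proposition 3.1.* By Gronwall's lemma there is $\Lambda>0$ such that $|\nabla^kg^r|\le C_ke^{\Lambda k|r|}$ on each shell, for $k\ge1$ (see [BR], [Zw]). Choose $\ell'>\ell$ and $K$ with $(\ell'+4\Lambda/K)\sigma\le\rho$. Put $E=h^{-\ell'\sigma/K}$ and $H=h^{-\Lambda\sigma/K}$. Let
$$\chi=\phi\big(E^{-2}\|Dg^T\|_{HS}^2\big),$$
where $\phi$ is smooth with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

For almost every $z$ with $\lambda(z)\le\ell$, we have $\|Dg^r(z)\|_{HS}\le E$ for all $|r|\le\sigma L/K$, once $R$ is large. This gives a) for $\chi$. It follows for $\chi_K$ because $\lambda$ and $\mu$ are invariant.

For b), note that $\nabla^j\chi=O(H^{3j})$. Let $c_k=\chi_k\cdot c\circ g^{kT}$ and $H_k=H^3E^k$. We show by induction that $\nabla^jc_k=O(H_k^j)$ for all $j$. We have $c_{k+1}=\chi\cdot c_k\circ g^T$. By the chain rule, $\nabla^j(c_k\circ g^T)$ is bounded by a sum of products $\prod_i\big(H_k|\nabla^{j_i}g^T|\big)$ with $j_i\geq1$ and $\sum j_i=j$. On ${\rm supp}\,\chi$, a factor with $j_i=1$ is $O(H_kE)=O(H_{k+1})$. A factor with $j_i\ge2$ is $O(H_kH^{j_i})=O(H_k^{j_i})$. This completes the induction.

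Composition with $g^r$, $|r|\le|T|$, costs at most a factor $H$ per derivative, and $HH_K\le h^{-\rho}$. $\square$

*Proof of proposition 3.2.* We treat the time $+s$, the other case being symmetric, and write $\Gamma=F\circ\pi\circ g^s$.

*First step.* Let $(z,v)$ be stretched, with $z\in X$, and put $l=|Dg^s(z)\Pi_z^+v|^{-1}$. We claim that for large $s$ we have $l\le1$ and
$$|\Gamma(z+rlv)-\Gamma(z)|\ge c|r|\qquad\text{for }|r|\le r_0,\tag{B.1}$$
with constants $c>0$ and $r_0\in(0,1]$ independent of $z,v,s$.

The second bound of (3.2), at the point $g^sz$, gives
$$l\,|Dg^{t}(z)\Pi^+_zv|\le C_0e^{-(\lambda-\varepsilon)(s-t)},\qquad0\le t\le s.$$
For $t=0$ this and (3.3) give $l\le C_0e^{-\varepsilon s}$. Put $\lambda'=\lambda-\gamma$. The third bound of (3.2), together with (3.3), gives
$$l\,|Dg^t(z)(1-\Pi_z^+)v|\le C_0^2\,e^{-\lambda'(s-t)}\,e^{-(\gamma/2-\varepsilon)s}.$$
So, for large $s$, we have $l\,|Dg^t(z)v|\le2C_0e^{-\lambda'(s-t)}$. Moreover $l\,Dg^s(z)v$ is within $o(1)$ of a unit vector of $E^+(g^sz)$.

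Divide $[0,s]$ by points $t_k$ into steps of length between $1/2$ and $1$. Let $x_k$ be the normal coordinates of $g^{t_k}(z+rlv)$ centered at $z_k=g^{t_k}z$. Each step equals its differential up to an error $O(|x_k|^2)$, and $x_0=rlv+O(|rlv|^2)$. Since $C(z_k)\le C_0e^{\varepsilon(s-t_k)}$, the first bound of (3.2) and symplecticity give, for $i\le k$,
$$\|Dg^{t_k-t_i}(z_i)\|\le CC_0\,e^{\varepsilon(s-t_k)}e^{(\lambda+\varepsilon)(t_k-t_i)} .$$
Suppose that $|x_i|\le3C_0|r|e^{-\lambda'(s-t_i)}$ for $i<k$. Since $2\lambda'-\lambda-\varepsilon\ge\gamma$ and $\varepsilon\le\lambda'$, summing the propagated errors gives
$$\big|x_k-rl\,Dg^{t_k}(z)v\big|\le Cr^2e^{\varepsilon(s-t_k)}\sum_{i\le k}e^{(\lambda+\varepsilon)(t_k-t_i)}e^{-2\lambda'(s-t_i)}\le C'r^2e^{-\lambda'(s-t_k)} .$$
For $|r|\le r_0$ small, the supposed bound thus holds for $x_k$ too, and by induction for all $k$. At the last step the error is $O(r^2)$. Since $|d(F\circ\pi)e|\ge|e|/C_0$ on $E^+(g^sz)$, we obtain (B.1), after reducing $r_0$.

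*Second step.* For $a>0$, let $S_a$ be the set of $r\in I'$ with $|\Gamma(z+rv)-y_0|\le a$. For $r\in S_a$, let $l(r)$ be the number $l$ attached to the pair $(z+rv,v)$, and let $I_r$ be the interval of center $r$ and radius $r_0l(r)/5$. By (B.1), the points of $S_a\cap5I_r$ lie within $2al(r)/c$ of $r$. Hence
$$|S_a\cap5I_r|\le\frac{10a}{cr_0}\,|I_r| .$$
By Vitali's lemma there are disjoint intervals $I_r$ whose fivefold enlargements cover $S_a$. They lie in an interval of length $4$, so $|S_a|\le Ca$. The integral in (3.4) is therefore equal to
$$\int_0^\infty|S_a|\,\frac a{\delta^2}\,e^{-a^2/2\delta^2}da\le C_1\delta .\qquad\square$$
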